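\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SM}{\mathcal{SM}}
\newcommand{\SI}{\mathcal{SI}}
\newcommand{\BI}{\mathcal{BI}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\spn}[1]{\langle #1\rangle}
\newcommand{\sq}[1]{[\![#1]\!]}

\begin{document}
\title[The hyperelliptic Torelli group]{The rational abelianization of the hyperelliptic Torelli group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the first rational homology of the hyperelliptic Torelli group of genus $g$, as a module over the hyperelliptic mapping class group, for every $g\ge3$. Its dimension is $614$ for $g=3$ and $(20g^4+36g^3-5g^2-9g-6)/6$ for $g\ge4$.
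\end{abstract}
\maketitle

\section{Introduction}
Let $\Sigma_g$ be a closed oriented surface of genus $g$ with a hyperelliptic involution $\iota$, and let $\cdot$ be the intersection form on $H=H_1(\Sigma_g;\Z)$. The centralizer $\SM_g$ of $\iota$ in the mapping class group is {\em the hyperelliptic mapping class group}. The kernel $\SI_g$ of its action on $H$ is {\em the hyperelliptic Torelli group}. We write $\SM_g[m]\subset\SM_g$ and $\Gamma[m]\subset\Sp(H)$ for the kernels of the actions on $H/mH$. This paper computes $H_1(\SI_g;\Q)$ for all $g\ge3$.

For the full Torelli group, the abelianization was found by Johnson \cite{Johnson}. The hyperelliptic group is the fundamental group of a component of the branch locus of the period map, and Hain \cite{Hain} raised the problem of understanding its generators and finiteness properties. Mess \cite{Mess} had shown that $\SI_2$ is free of infinite rank. Brendle, Childers and Margalit \cite{BCM} proved that $H_{g-1}(\SI_g;\Z)$ is infinitely generated; see Spiridonov \cite{Spiridonov} for recent work on this group when $g=3$.

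As far as we know, the literature gives only lower bounds for the dimension of $H_1(\SI_g;\Q)$ when $g\ge3$. Kordek and Margalit \cite{KM} obtained a quartic one from the second Johnson homomorphism and the level $4$ braid group. Further classes come from the Weierstrass points, by Colombo \cite{Colombo} and Luo and Watanabe \cite{LW}, and from the signature, by Morita \cite{Morita} and Endo \cite{Endo}. We show that these classes give everything when $g\ge4$, and that there is exactly one more irreducible summand when $g=3$.

Generators of $\SI_g$ are described as follows. The quotient $\Sigma_g/\iota$ is a sphere $S^2$ with a set $W$ of $2g+2$ branch points, one of which we call $\infty$. By Birman and Hilden \cite{BH}, $\SM_g/\spn{\iota}$ is the mapping class group of $(S^2,W)$. Let $P$ be its pure subgroup. A'Campo \cite{ACampo} showed that the pure braid group on $2h+1$ strands acts on the homology of the double cover of the disk through the whole level $2$ subgroup of $\Sp_{2h}(\Z)$. This gives an exact sequence
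\[
1\to\SI_g\to P\to\Gamma[2]/\{\pm1\}\to1.
\]
The kernel $\BI_{2g+1}$ of the action of the braid group $B_{2g+1}$ on $H$ is the kernel of the Burau representation at $-1$. It maps onto $\SI_g$, with kernel generated by the square of the full twist.

An {\em $r$-curve} is a simple closed curve $c\subset S^2-W$, together with a disk which it bounds and which contains exactly $r$ points of $W$. We denote the set of these points by $A(c)$. If $r=2h+1$, the homology of the preimage of the disk is a unimodular sublattice $U(c)\subset H$ of rank $2h$. The square $T_c^2$ of the Dehn twist then lies in $\SI_g$, where it is the twist about the preimage of $c$. Brendle, Margalit and Putman proved the following.

\begin{theorem}[\cite{BMP}]\label{thm:BMP}
The groups $\BI_{2g+1}$ and $\SI_g$ are generated by the elements $T_c^2$, where $c$ runs over the $3$-curves and $5$-curves with $\infty\notin A(c)$.
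\end{theorem}

Let $V_k$ be the irreducible algebraic representation of $\Sp(H\otimes\Q)$ with highest weight $[k,k]$. Let $\St$ be the quotient of the permutation module $\Q^W$ by the constants. Set $E_g=0$ for $g\ge4$. For $g=3$, consider the graph on the $364$ lines of $H/3H$ in which distinct orthogonal lines are adjacent. It is strongly regular with parameters $(364,120,38,40)$, so its eigenvalues are $120,8,-10$, with multiplicities $1,195,168$. Let $E_3$ be the rational eigenspace for $8$. It is absolutely irreducible, since $\Sp(H/3H)$ has three orbits on pairs of lines.

\begin{theorem}\label{thm:main}
When $g\ge3$, there is an isomorphism of $\SM_g$-modules
\[
H_1(\SI_g;\Q)\cong V_2\oplus(V_1\otimes\St)\oplus H_1(\SM_g[4];\Q)\oplus\Q\oplus E_g.
\]
The dimension is $614$ if $g=3$, and $\frac16(20g^4+36g^3-5g^2-9g-6)$ if $g\ge4$.
\end{theorem}

Since the full twist has nonzero exponent sum, the first Betti number of $\BI_{2g+1}$ is larger by one. We do not determine the torsion of $H_1(\SI_g;\Z)$.

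\begin{corollary}\label{cor:betti}
When $g\ge3$, every finite index subgroup $G\subset\SM_g$ containing $\SI_g$ satisfies
\[
\dim H_1(G;\Q)=\dim\bigl(H_1(\SM_g[4];\Q)\oplus E_g\bigr)^G.
\]
\end{corollary}

The plan of the proof resembles the one which Hirose and Sato \cite{HS} used for the level $2$ mapping class group of a non-orientable surface. There one cuts down a known generating set by relations among squares of Dehn twists, and matches the resulting upper bound with a Johnson homomorphism defined by the Magnus expansion at a marked point. Our generating set is infinite, so we count multiplicities of representations instead of generators.

In Section 2, we derive the relations. In Section 3, we use them to obtain an upper bound. The use of bounded generation there is borrowed from Gaifullin's work \cite{Gaifullin} on the full Torelli group. In Section 4, we evaluate the Johnson homomorphisms at all the Weierstrass points. In Section 5, we show that the upper bound is attained. Appendix A treats the summand $E_3$.

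\section{Relations among the generators of $\SI_g$}
From now on $g\ge3$. Set $M=H_1(\SI_g;\C)$, a module over $\Gamma[2]$. For an $r$-curve $c$ with $r$ odd, let $[c]\in M$ be the class of $T_c^2$. It is zero if $r=1$. Curves with the same set $A(c)$ lie in one $P$-orbit. A'Campo's theorem, applied to both sides of $c$, shows that
\begin{equation}\label{eq:stab}
\text{the stabilizer of $U(c)$ in $\Gamma[2]$ fixes $[c]$.}
\end{equation}

We use the Birman exact sequence for an arc, as in Brendle and Margalit \cite{BM}. Let $\alpha$ be an arc joining $p,q\in W$ and otherwise missing $W$. Let $t$ be the twist about the boundary of a regular neighborhood of $\alpha$. Collapse $\alpha$ to a point $*$, and set $W'=W-\{p,q\}$ and $F=\pi_1(S^2-W',*)$. The pushes of $\alpha$ form a subgroup $\Pi_\alpha\subset P$, which is a central extension
\[
1\to\spn{t}\to\Pi_\alpha\to F\to1.
\]
A simple loop $\gamma\in F$ bounding a disk has two parallel curves: $c_\gamma$ inside the disk, and $c'_\gamma$ enclosing the disk together with $\alpha$. We orient such loops so that $T_{c'_\gamma}T_{c_\gamma}^{-1}$ is a lift of $\gamma$.

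A {\em geometric basis} is a standard system $z_1,\dots,z_{2g}$ of such loops, each enclosing one point of $W'$, with $z_1\cdots z_{2g}=1$. Any product of the $z_i$ with increasing indices is again represented by such a loop.

Let $F^+\subset F$ consist of the words of even length, and let $\Lambda\cong\Z^{2g-2}$ be the first homology of the closed double cover of $S^2$ branched over $W'$. We write $\Lambda$ multiplicatively. Let $K$ be the kernel of $F^+\to\Lambda$. In $F/K$, every odd element is an involution which inverts $\Lambda$.

The group $K$ is normally generated in $F$ by the $z_i^2$ and the $(z_iz_jz_l)^2$ with $i<j<l$. Indeed, the first relations turn $F^+$ into the fundamental group of the closed cover, and the second make its generators $z_1z_i$ commute. These normal generators have lifts $T_{c'_\gamma}^2T_{c_\gamma}^{-2}\in\SI_g$, and $\spn{t}\cap\SI_g=1$. Hence each element of $K$ has a unique lift to $\Pi_\alpha\cap\SI_g$.

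It follows that $F/K$ acts on the space $M^t$ of $t$-fixed vectors, and that lifting defines an $F$-equivariant homomorphism $j:K\to M^t$. For odd $y\in F$, we set $\sq{y}=j(y^2)$. For an odd simple loop $\gamma$ as above,
\begin{equation}\label{eq:simple}
\sq{\gamma}=[c'_\gamma]-[c_\gamma].
\end{equation}
Here $[c'_\gamma]$ is fixed by the loops inside $c'_\gamma$, and $[c_\gamma]$ is fixed by the loops outside $c_\gamma$.

\begin{lemma}\label{lem:generate}
Let $c$ be an $r$-curve with $r=3$ or $5$. Then $P$ is generated by the stabilizer of $c$ and the groups $\Pi_\alpha$, where $\alpha$ runs over the arcs inside $c$.
\end{lemma}

\begin{proof}
Use Artin's pure braid generators $A_{il}$, numbered so that $c$ is the round curve about $1,\dots,r$. Those with $l\le r$ or $i>r$ fix $c$. Let $l>r$. The product $A_{1l}\cdots A_{rl}$ fixes $c$. For $i<r$, the product $A_{il}A_{i+1,l}$ lies in $\Pi_\alpha$ for the segment $\alpha$ from $i$ to $i+1$. Since $r$ is odd, the subgroup in question contains $A_{1l}$, and then successively $A_{2l},\dots,A_{rl}$.
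\end{proof}

Let $a\in H$ be the class of the preimage of $\alpha$, with some orientation, and set $L=a^\perp/\Z a$. Elements of $\Pi_\alpha$ act on $H$ up to sign, and we choose the sign so that $a$ is fixed. Write $U(c'_{z_i})=\spn{a,b_i}$ with $a\cdot b_i=1$.

\begin{lemma}\label{lem:translation}
There is an isomorphism $\Lambda\to2L$, $h\mapsto\vec h$, sending $z_iz_l$ to $2(b_i-b_l)$, such that every lift of $h$ to $\Pi_\alpha$ acts by
\[
b\mapsto b+\vec h \bmod a\quad(a\cdot b=1),\qquad
v\mapsto v+(\vec h\cdot v)a\quad(v\in a^\perp).
\]
\end{lemma}

\begin{proof}
The lift $T_{c'_{z_i}}$ of $z_i$ acts as $1$ on $\spn{a,b_i}$ and as $-1$ on its orthogonal complement. So it acts on the affine lattice $\{b\mid a\cdot b=1\}/\Z a$ by $b\mapsto2b_i-b$, while $t$ acts trivially. Thus $z_iz_l$ is the translation by $2(b_i-b_l)$.

The classes $a,b_1,\dots,b_{2g}$ generate $H$, so the translations fill $2L$. This group has the same rank as $\Lambda$, which gives the isomorphism. The second formula follows from the first, because the action is symplectic.
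\end{proof}

All our relations come from the next identity.

\begin{lemma}\label{lem:identity}
Let $x\in F$ be even, let $y,y'\in F$ be odd, and set $w=yy'$. Then
\[
\sq{xy}-w\sq{xy'}-\sq{y}+xw\sq{y'}=j(xwx^{-1}w^{-1}).
\]
\end{lemma}

\begin{proof}
Both sides of
\[
(xy)^2\cdot w(xy')^{-2}w^{-1}
=(xyx)y^2(xyx)^{-1}\cdot(xw)y'^{-2}(xw)^{-1}\cdot xwx^{-1}w^{-1}
\]
reduce to $xyxy^2x^{-1}y'^{-1}x^{-1}w^{-1}$. Apply $j$, and note that $xyx=y$ in $F/K$ and that $y$ fixes $\sq{y}$.
\end{proof}

Let $M'\subset M$ be the span of the classes of the $3$-curves $c$ with $\infty\notin A(c)$.

\begin{proposition}\label{prop:five}
The group $P$ acts trivially on $M/M'$, and $M/M'$ is finite dimensional.
\end{proposition}

\begin{proof}
We work in $M/M'$. Let $c$ be a $5$-curve with $\infty\notin A(c)$, and let $\alpha$ be an arc inside it. By Theorem \ref{thm:BMP} and Lemma \ref{lem:generate}, it suffices to show that $F$ fixes $[c]$. Choose a geometric basis such that $c=c'_{z_1z_2z_3}$ and $z_{2g}$ encloses $\infty$. We show that $z_4$ fixes $[c]$. The same argument applies to $z_5,\dots,z_{2g-1}$.

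For $1\le i\le4$, let $Q_i=\sq{\gamma_i}$, where $\gamma_i$ is $z_1z_2z_3z_4$ with $z_i$ omitted. By \eqref{eq:simple}, we have $\sq{z_i}=0$ and $Q_i=[c'_{\gamma_i}]$. So $Q_i$ is fixed by the three letters of $\gamma_i$, and is unchanged if these letters are permuted cyclically.

Add the identities of Lemma \ref{lem:identity} for $(x,y,y')=(z_1z_2,z_3,z_4)$ and $(z_3z_4,z_1,z_2)$. The commutators cancel. Doing the same with the four indices shifted cyclically, we obtain
\[
Q_2+Q_4=z_1Q_1+z_3Q_3,\qquad Q_1+Q_3=z_2Q_2+z_4Q_4.
\]
Set $J_i=(z_i-1)Q_i$ and $J'_i=(z_l-1)z_iQ_i$, where $l\le4$ and $l\ne i$. The latter does not depend on $l$, because $\Lambda$ is abelian and $z_lz_{l'}$ fixes $Q_i$ for $l,l'\ne i$. Applying $z_1-1$, $z_3-1$, $z_2-1$ and $z_4-1$ to the first equation gives
\[
J'_3=J_1,\qquad J'_1=J_3,\qquad J_2=J_4=J'_1+J'_3.
\]
Thus $J_2=J_4=J_1+J_3$. The second equation likewise gives $J_1=J_3=J_2+J_4$. Hence $J_4=4J_4$, and $z_4$ fixes $Q_4=[c]$.
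\end{proof}

Next we find relations among $3$-curves. Given a geometric basis, let $s_1,s_2,s_3\in\Lambda$ be the classes of $z_1z_2$, $z_3z_4$, $z_5z_6$. They are part of a basis of $\Lambda$ if $g\ge4$. If $g=3$, then $s_1,s_2$ are part of a basis and $s_1s_2s_3=1$.

Define $y_n$ for $n\in\Z$ by $y_0=z_3$ and $y_ny_{n+1}=z_3z_4$. Replacing $(z_3,z_4)$ by $(y_n,y_{n+1})$ gives another geometric basis, the image of the first under a power of a half twist. Set
\[
Y_n=\sq{y_n},\qquad G_n=\sq{z_1z_2y_n}.
\]
Since $y_{n+2}=(z_3z_4)^{-1}y_n(z_3z_4)$, we have $Y_{n+2}=s_2^{-1}Y_n$. Lemma \ref{lem:identity} shows that
\begin{equation}\label{eq:first}
G_n-s_2G_{n+1}-Y_n+s_1s_2Y_{n+1}\quad\text{is independent of $n$.}
\end{equation}
Subtracting two consecutive instances, we get
\begin{equation}\label{eq:second}
G_n-(1+s_2)G_{n+1}+s_2G_{n+2}=(1+s_1)Y_n-(1+s_1s_2)Y_{n+1}.
\end{equation}
By \eqref{eq:simple} and the sentence after it,
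\begin{equation}\label{eq:kill}
(s_1-1)(s_3-1)G_n=0,\qquad(z_2y_n-1)(s_3-1)G_n=0.
\end{equation}
Eliminate $Y_1$ from \eqref{eq:second} for $n=0,1$, and use
\[
(1+s_1s_2)^2-s_2(1+s_1)^2=(s_2-1)(s_1^2s_2-1).
\]
Together with \eqref{eq:kill}, this yields
\begin{equation}\label{eq:Delta}
\Delta\sq{z_3}=0,\quad\text{where }\Delta=(s_1-1)(s_2-1)(s_3-1)(s_1^2s_2-1).
\end{equation}

For a vector $v$ in a finite dimensional $\C[\Lambda]$-module, we write $v_\chi$ for its component in the generalized eigenspace of a character $\chi:\Lambda\to\C^*$.

\begin{proposition}\label{prop:three}
Let $c$ be a $3$-curve and $\alpha$ an arc inside it. Then $\C[\Lambda][c]$ is finite dimensional. If $\chi\ne1$ and $[c]_\chi\ne0$, then
\begin{enumerate}
\item $\chi$ has order $2$, or $g=3$ and $\chi$ has order $3$;
\item $[c]_\chi$ is an eigenvector of $\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
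Call a geometric basis {\em adapted} if $z_3$ encloses the point of $A(c)-\{p,q\}$. All such loops $z_3$ are conjugate under $F^+$. So \eqref{eq:Delta} gives $\Delta[c]=0$ for every adapted basis.

Let $\chi$ have finite order $d\ge2$. Write $\chi=\zeta^\phi$, where $\zeta=e^{2\pi i/d}$ and $\phi:\Lambda\to\Z/d\Z$ is surjective. If $d$ is even, then $\phi$ divides $W'$ into two nonempty sets of even size, so that $\phi(z_iz_l)$ is odd exactly when the two points lie in different sets. In this case we order the points so that $\phi(s_1)$ and $\phi(s_2)$ are odd.

By A'Campo's theorem, changing the basis by pure mapping classes moves $(s_1,s_2,s_3)$ by an arbitrary element of the level $2$ subgroup of $\Sp(\Lambda)$. This subgroup is transitive on the surjections $\Lambda\to\Z/d\Z$ with a given reduction modulo $\gcd(2,d)$. Therefore there are adapted bases of each of the following kinds:
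\begin{itemize}
\item[(a)] $\chi(s_1)=\zeta$ and $\chi(s_2)=\zeta^{-1}$, and also $\chi(s_3)\ne1$ if $g\ge4$ and $d\ge3$;
\item[(b)] $\chi(s_1)=\chi(s_2)=\zeta$.
\end{itemize}
We have $\chi(\Delta)\ne0$ for (a) if $g\ge4$ and $d\ge3$, and for (b) if $g=3$ and $d\ge4$.

Let $Z\subset\Hom(\Lambda,\C^*)$ be the common zero set of the elements $\Delta$ of all adapted bases. Each $\Delta$ vanishes exactly on a union of four algebraic subgroups. By the Noetherian property, $Z$ is a finite union of algebraic subgroups. It contains no character of order $5$, so all these subgroups are finite. This proves finite dimensionality, and (1) follows from the previous paragraph.

For (2), take a basis of kind (a). The three factors of $\Delta$ other than $s_3-1$ are invertible on the $\chi$-component, so $s_3$ fixes $[c]_\chi$. The same holds for the images of $s_3$ under the stabilizer of $\chi$ in the level $2$ subgroup. This stabilizer has finite index in $\Sp(\Lambda)$, so these images generate a finite index subgroup of $\Lambda$. Thus $\Lambda$ acts on $\C[\Lambda][c]_\chi$ through a finite group, and hence by $\chi$.
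\end{proof}

\section{An upper bound}
In this section, we bound the multiplicity of each irreducible representation in $M$. For $v\in H$, let $T_v(u)=u+(v\cdot u)v$ be the transvection. We use the following known facts.
\begin{enumerate}
\item[(F1)] $\Sp(H)$ is a finite product of cyclic root subgroups \cite{Tavgen}.
\item[(F2)] A finite dimensional representation of $\Gamma[2]$ over $\Q$ agrees with an algebraic representation of $\Sp_{2g}$ on a finite index subgroup \cite[\S16]{BMS}.
\item[(F3)] $\Gamma[m]$ is generated by the elements $T_v^m$ \cite{Mennicke}.
\item[(F4)] In an irreducible algebraic representation of $\Sp_{2g}(\C)$, the space fixed by $\Sp_{2h}\times\Sp_{2g-2h}$ has dimension at most $1$. For $h=1$, it is nonzero only for the highest weights $[k,k]$ \cite[\S12.3]{GW}.
\end{enumerate}

Let $c$ be a $3$-curve and $v\in H$. Choose a primitive vector $a\in U(c)\cap v^\perp$, and write $U(c)=\spn{a,b}$ with $a\cdot b=1$. Since $B_3\to\mathrm{SL}_2(\Z)$ is onto, $a$ comes from an arc $\alpha$ inside $c$. Let $h\in\Lambda$ satisfy $\vec h=2(v\cdot b)v$. Lemma \ref{lem:translation} gives $T_v^{2n}U(c)=h^nU(c)$, and so \eqref{eq:stab} gives
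\begin{equation}\label{eq:transvection}
T_v^{2n}[c]=h^n[c]\qquad(n\in\Z).
\end{equation}

\begin{lemma}\label{lem:finite}
The space $M$ is finite dimensional.
\end{lemma}

\begin{proof}
By \eqref{eq:transvection} and Proposition \ref{prop:three}, every group $\spn{T_v^2}$ acts locally finitely on $M'$.

A root subgroup is generated by a transvection or by a product $T_{u+v}T_u^{-1}T_v^{-1}$ with $u\cdot v=0$, whose factors commute. So (F1) gives $\Sp(H)=\spn{T_{v_1}}\cdots\spn{T_{v_r}}$ for some $v_1,\dots,v_r$. Separating the parities of the exponents, we see that $\Gamma[2]$ is a finite union of sets $\spn{T_{u_1}^2}\cdots\spn{T_{u_r}^2}\gamma$ with $\gamma\in\Gamma[2]$.

Hence every $\Gamma[2]$-orbit in $M'$ spans a finite dimensional space. Finitely many orbits span $M'$, and Proposition \ref{prop:five} completes the proof.
\end{proof}

Let $\rho$ be the action of $\Gamma[2]$ on $M$. By (F2), it agrees with an algebraic action $\rho'$ on a normal subgroup of finite index. The operators $\rho'(\gamma)^{-1}\rho(\gamma)$ commute with this subgroup, and hence with all of $\rho'$ by Zariski density. So they form a representation with finite image.

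Thus $M$ is a direct sum of irreducible modules $V\otimes N$, where $V$ is algebraic and $N$ has finite image. Let $M^{\fin}$ be the sum of those with $V$ trivial. By Proposition \ref{prop:five},
\begin{equation}\label{eq:determined}
\begin{gathered}
\text{an equivariant map from $M$ to a nontrivial irreducible}\\
\text{module is determined by its restriction to $M'$.}
\end{gathered}
\end{equation}
By \eqref{eq:stab}, Zariski density and (F4), every $V$ which occurs is therefore one of the $V_k$. In this section we write $V_k$ for its complexification.

We realize $V_k$ as the space of homogeneous polynomials of degree $k$ in $\xi\wedge\eta$, restricted to the pairs with $\xi\cdot\eta=0$. For a unimodular sublattice $U\subset H$, write $v_U$ for the orthogonal projection of $v$ to $U$, and set
\[
\omega_U(\xi,\eta)=\xi_U\cdot\eta_U.
\]
If $U\ne0,H$, then $\omega_U^k$ spans the vectors of $V_k$ fixed by $\Sp(U)\times\Sp(U^\perp)$. Note that $\omega_{U^\perp}=-\omega_U$ in $V_1$.

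Given $\alpha$ and a pair $(\xi,\eta)$ with $\xi\cdot\eta=0$, define a linear form on $L$ by
\[
\ell(v)=(a\cdot\xi)(v\cdot\eta)-(v\cdot\xi)(a\cdot\eta).
\]
Every linear form on $L\otimes\C$ arises in this way, with $a\cdot\xi=1$ and $a\cdot\eta=0$. Applying Lemma \ref{lem:translation} to a symplectic basis of $U$ or of $U^\perp$, we find for $h\in\Lambda$ that
\begin{equation}\label{eq:slope}
\omega_{hU}(\xi,\eta)-\omega_U(\xi,\eta)=
\begin{cases}
-\ell(\vec h_U)&\text{if }U\subset a^\perp,\\
\ell(\vec h_{U^\perp})&\text{if }a\in U.
\end{cases}
\end{equation}

\begin{lemma}\label{lem:mixed}
If $k\ge1$ and $N$ is a nontrivial irreducible module with finite image, then $V_k\otimes N$ does not occur in $M$.
\end{lemma}

\begin{proof}
Let $f:M\to V_k\otimes N$ be equivariant. We may assume that $-1$ acts trivially on $N$, since it does so on $M$ and $V_k$. For a $3$-curve $c$, we have $f[c]=\omega_{U(c)}^k\otimes\nu$, where $\nu$ is fixed by the stabilizer of $c$.

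Let $\alpha$ be an arc inside $c$. The group $\Lambda$ acts unipotently on the $t$-fixed vectors of $V_k$, so $(f[c])_\chi=\omega_{U(c)}^k\otimes\nu_\chi$. By \eqref{eq:slope}, $\Lambda$ does not fix $\omega_{U(c)}^k$. Proposition \ref{prop:three}(2) therefore forces $\nu_\chi=0$ for all $\chi\ne1$.

So $\nu$ is fixed by $\Lambda$, $t$ and $T_c$, and hence by $\Pi_\alpha$. By Lemma \ref{lem:generate}, it is fixed by $P$. Thus $\nu=0$, and $f=0$ by \eqref{eq:determined}.
\end{proof}

\begin{lemma}\label{lem:algebraic}
The multiplicity of $V_k$ in $M$ is at most $2g+1$ for $k=1$, at most $1$ for $k=2$, and $0$ for $k\ge3$.
\end{lemma}

\begin{proof}
Let $f:M\to V_k$ be equivariant. By (F4), there are numbers $\kappa(A)$ such that $f[c]=\kappa(A(c))\,\omega_{U(c)}^k$ for all $3$-curves and $5$-curves $c$.

Take any arc $\alpha$ and any geometric basis. Let $1,2$ denote the points enclosed by $z_1,z_2$. Let $i_n$ be the point enclosed by $y_n$, which depends only on the parity of $n$. Write $G_n=[c'_n]-[c_n]$ as in \eqref{eq:simple}.

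The chain of three arcs joining the first four points gives linearly independent classes $u,v,w\in L$. The curves $c_n$ are obtained from $c_0$ by half twists about the third arc. So for suitable orientations, $u\cdot v=1$, $u\cdot w=0$, and the image of $U(c_n)$ in $L$ is $\spn{u,v+nw}$. Choose $h$ and $(\xi,\eta)$ so that
\[
\vec h=2v,\qquad\ell(u)=0,\qquad\ell(v)=\ell(w)=\tfrac12.
\]
Then $\ell(\vec h)=1$ and $\ell(\vec h_{U(c_n)})=n+1$. The projections of $\vec h$ to $U(c_n)$ and to $U(c'_n)$ agree modulo $a$. By \eqref{eq:slope}, the affine function $r\mapsto\omega_{h^rU}(\xi,\eta)$ has slope $-n$ for $U=U(c'_n)$, slope $-n-1$ for $U=U(c_n)$, and slope $1$ for $U=U(c'_{y_n})$.

Apply $h^r$ and then $f$ to \eqref{eq:first}, evaluate at $(\xi,\eta)$, and take the coefficient of $r^k$. The translations $s_1,s_2$ do not affect this coefficient. We conclude that
\[
\kappa(p,q,1,2,i_n)(-n)^k-\kappa(1,2,i_n)(-n-1)^k-\kappa(p,q,i_n)
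\]
has constant first differences, and so is an affine function of $n\in\Z$. Here the six distinct points $p,q,1,2,i_0,i_1\in W$ are arbitrary.

If $k\ge2$, the coefficient of $n^k$ for even $n$ gives $\kappa(p,q,1,2,i_0)=\kappa(1,2,i_0)$. Hence $\kappa$ is constant. If $k\ge3$, the coefficient of $n^{k-1}$ then gives $\kappa=0$.

If $k=1$, the slopes for even and odd $n$ agree. So $e(p,q)=\kappa(B\cup\{p,q\})-\kappa(B)$ does not depend on the triple $B\subset W'$. Splitting a set of five points in two ways, we get
\[
\kappa(i,i',l)-\kappa(i,i',p)=e(l,q)-e(p,q).
\]
Since $|W|\ge8$, the left side depends only on $(l,p)$. Thus there are numbers $x_l$ such that $\kappa(B)=\sum_{l\in B}x_l$ for all triples $B$. On the triples avoiding $\infty$, this leaves $2g+1$ parameters.

In each case the bound follows from \eqref{eq:determined}.
\end{proof}

\begin{lemma}\label{lem:level}
The group $\Gamma[4]$ acts trivially on $M^{\fin}$ if $g\ge4$, and $\Gamma[12]$ does so if $g=3$.
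\end{lemma}

\begin{proof}
Let $N$ be a nontrivial irreducible summand of $M^{\fin}$. It is spanned by the images of the $3$-curves. By \eqref{eq:transvection} and Proposition \ref{prop:three}(1), these images are fixed by every $T_v^4$ if $g\ge4$, and by every $T_v^{12}$ if $g=3$. Now apply (F3).
\end{proof}

\section{The Johnson homomorphisms $\tau_w:\BI_{2g+1}\to\Hom(H,H^{\otimes3})$}
Fix $w\in W$, and remove from $\Sigma_g$ a small $\iota$-invariant disk about the point over $w$. The fundamental group $\pi$ of the remaining surface, based on its boundary, is free. With $w$ in the role of $\infty$, the group $\BI_{2g+1}$ acts on $\pi$.

Let $\theta:\pi\to\prod_{m\ge0}H^{\otimes m}$ be the Magnus expansion sending each member $\gamma$ of a free basis to $1+[\gamma]$, and let $\theta_3$ be its component of degree $3$. By Theorem \ref{thm:BMP}, $\BI_{2g+1}$ is generated by separating twists, so it acts trivially on $\pi/[\pi,[\pi,\pi]]$. Hence the second Johnson homomorphism
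\[
\tau_w(\varphi)([\gamma])=\theta_3(\varphi(\gamma)\gamma^{-1})
\]
is defined on it.

Let $c$ be a $(2h+1)$-curve with $w\notin A(c)$, and set $U=U(c)$. For a symplectic basis $e_i,f_i$ of $U$, set $\Omega_U=\sum_{i=1}^h(e_i\otimes f_i-f_i\otimes e_i)$. In a suitable free basis of $\pi$, the element $T_c^2$ conjugates $2h$ generators by a word with expansion $1\pm\Omega_U+\cdots$, and fixes the others. Up to an overall sign, this gives Morita's formula \cite{Morita}
\begin{equation}\label{eq:tau}
\tau_w(T_c^2)(\xi)=\xi_U\otimes\Omega_U-\Omega_U\otimes\xi_U.
\end{equation}

For $A\subset W$, let $1_A\in\St$ be the class of its characteristic function. The next lemma puts the classes of \cite{Morita,Colombo,LW} in the form we need.

\begin{lemma}\label{lem:johnson}
There is an $\SM_g$-equivariant homomorphism
\[
\tau:\SI_g\to V_2\oplus(V_1\otimes\St),\qquad
\tau(T_c^2)=\bigl(\omega_{U(c)}^2,\ \omega_{U(c)}\otimes1_{A(c)}\bigr).
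\]
\end{lemma}

\begin{proof}
Let $\xi\cdot\eta=0$. Pairing \eqref{eq:tau} with $\eta\otimes\xi\otimes\eta$ gives $2\omega_U(\xi,\eta)^2$. Contracting its first two factors and pairing the third with $\eta$ gives $-(2h+1)\omega_U(\xi,\eta)$. Both vanish when $U=H$, that is, on the kernel of $\BI_{2g+1}\to\SI_g$.

The first expression gives the component of $\tau$ in $V_2$. The second gives a homomorphism $f_w:\SI_g\to V_1$ with $f_w(T_c^2)=-|A(c)|\,\omega_{U(c)}$ when $w\notin A(c)$. When $w\in A(c)$, passing to the other disk gives
\[
f_w(T_c^2)=(2g+2-|A(c)|)\,\omega_{U(c)}.
\]
Hence $\frac1{2g+2}\sum_{w\in W}f_w\otimes1_{\{w\}}$ is the second component. Equivariance is clear on the generators.
\end{proof}

\section{A lower bound}
We now show that the bounds of Section 3 are attained.

\begin{lemma}\label{lem:lower}
The map $\tau$ induces an isomorphism
\[
M/M^{\fin}\cong\bigl(V_2\oplus(V_1\otimes\St)\bigr)\otimes\C.
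\]
\end{lemma}

\begin{proof}
The first component of $\tau$ is nonzero. The vectors $1_A$ with $|A|=3$ span $\St$, so the second component consists of $2g+1$ linearly independent $\Gamma[2]$-equivariant maps to $V_1$. By Schur's lemma, the map induced on $M$ is surjective and kills $M^{\fin}$. Lemmas \ref{lem:mixed} and \ref{lem:algebraic} show that its kernel is no larger.
\end{proof}

For $M^{\fin}$, we use three more known facts.
\begin{enumerate}
\item[(F5)] For $g\ge3$, every finite index subgroup $\Gamma\subset\Sp(H)$ has $H_1(\Gamma;\Q)=0$ and $H_2(\Gamma;\Q)\cong\Q$. This is Borel's stability theorem, with the range given in \cite{Tshishiku}.
\item[(F6)] The Meyer function restricts to a nonzero $\SM_g$-invariant homomorphism $\SI_g\to\Q$. Its value on $T_c^2$, for a $(2h+1)$-curve $c$, is proportional to $h(g-h)$ \cite{Endo}.
\item[(F7)] The level $4$ braid group $B_n[4]$ has first Betti number $3\binom n4+3\binom n3+\binom n2$ \cite{KM}.
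\end{enumerate}

\begin{lemma}\label{lem:five-term}
Let $G\subset\SM_g$ be a finite index subgroup containing $\SI_g$. Then $H_1(\SI_g;\Q)_G\to H_1(G;\Q)$ is surjective, and its kernel has dimension $1$.
\end{lemma}

\begin{proof}
By (F5), the five term exact sequence reads
\[
\Q\cong H_2(G/\SI_g;\Q)\to H_1(\SI_g;\Q)_G\to H_1(G;\Q)\to0.
\]
For $G=\SM_g$, the first map is nonzero, by (F6) and the finiteness of $H_1(\SM_g;\Z)$ \cite{BH}. For general $G$, the map $H_2(G/\SI_g;\Q)\to H_2(\SM_g/\SI_g;\Q)$ is onto by transfer. So the first map is nonzero by naturality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The module $M$ is semisimple over $\Gamma[2]$, and hence over $\SM_g$. Lemma \ref{lem:lower} identifies the complement of $M^{\fin}$.

The module $H_1(\SM_g[4];\C)$ has no trivial summand, because $H_1(\SM_g;\C)=0$. So Lemma \ref{lem:five-term} and (F6) give
\[
M^{\Gamma[4]}\cong H_1(\SM_g[4];\C)\oplus\C.
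\]
If $g\ge4$, this is all of $M^{\fin}$ by Lemma \ref{lem:level}. If $g=3$, its complement in $M^{\fin}$ is $E_3\otimes\C$ by Proposition \ref{prop:genus3}. This proves the isomorphism over $\C$, and therefore over $\Q$.

The group $\SM_g[4]$ is the quotient of $B_{2g+1}[4]$ by the square of the full twist, so its first Betti number is one less than the number in (F7). By the Weyl dimension formula, the total dimension is
\[
\frac{g(g-1)(2g-1)(2g+3)}3+(g-1)(2g+1)^2+3\binom{2g+2}4+\binom{2g+1}2+\dim E_g.
\]
This is the stated number.
\end{proof}

Corollary \ref{cor:betti} follows from Theorem \ref{thm:main} and Lemma \ref{lem:five-term}, since $G$ fixes no nonzero vector in $V_2\oplus(V_1\otimes\St)$.

\appendix
\section{The exceptional summand in genus $3$}
Let $g=3$. Let $M^{(3)}$ be the sum of the irreducible summands of $M^{\fin}$ on which $\Gamma[4]$ acts nontrivially.

\begin{proposition}\label{prop:genus3}
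We have $M^{(3)}\cong E_3\otimes\C$ as $\SM_3$-modules.
\end{proposition}

We first produce a class by differentiating a Jones representation. Kasahara \cite{Kasahara} used this device in genus $2$, at the parameter $-1$.

\begin{lemma}\label{lem:jones}
The module $M^{(3)}$ is nonzero.
\end{lemma}

\begin{proof}
Let $J_q:B_7\to\mathrm{GL}_{14}(\C)$ be the Hecke algebra representation for the Young diagram $(4,3)$, in seminormal form \cite{Jones,Wenzl}. It has the following standard properties.
\begin{itemize}
\item The generators satisfy $(J_q(\sigma_i)-q)(J_q(\sigma_i)+1)=0$.
\item The basis is indexed by standard tableaux. All axial distances are at most $4$, so $J_q$ is holomorphic near $q_0=e^{\pi i/3}$. At $q_0$, the matrix of $\sigma_i$ has nonzero entries between tableaux which differ by exchanging $i$ and $i+1$.
\item The full twist on the first $r$ strands is diagonal. Its entry is $q^{\binom r2+m}$, where $m$ is the sum of the contents of the boxes holding $1,\dots,r$.
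\end{itemize}
So the square of this twist has entries $q^{12},q^6$ for $r=3$, entries $q^{30},q^{24}$ for $r=5$, and the single entry $q^{54}$ for $r=7$. By Theorem \ref{thm:BMP}, $J_{q_0}$ is trivial on $\BI_7$. The derivative of $J_q$ at $q_0$ is therefore an additive $B_7$-equivariant map on $\BI_7$. Its traceless part $\delta$ descends to $\SI_3$.

Let $c$ be the round curve about $1,2,3$. The diagonal matrix $\delta(T_c^2)$ takes two different values, according to whether $1,2,3$ lie in one row. So it does not commute with $J_{q_0}(\sigma_3)$. The matrix $J_{q_0}(\sigma_3^2)$ has order $3$, and $J_{q_0}(\sigma_3)$ is a polynomial in it. Hence $\sigma_3^2$ has an eigenvalue of order $3$ on $M$. On $M/M^{(3)}$, its eigenvalues are $\pm1$ by Lemma \ref{lem:mixed}.
\end{proof}

Let $f:M\to M^{(3)}$ be the projection. A bar denotes reduction modulo $3$, and a {\em plane} is a nondegenerate $2$-dimensional subspace of $\bar H$. Let $S(U)\subset\Sp(\bar H)$ be the stabilizer of a plane $U$. For a $3$-curve $c$ and any one arc $\alpha$ inside it,
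\begin{equation}\label{eq:mod3}
\text{$S(\bar U(c))$ and the image of $\Pi_\alpha$ generate $\Sp(\bar H)$.}
\end{equation}
This follows from Lemma \ref{lem:generate}, since the braids inside $c$ map to $S(\bar U(c))$ and permute these arcs transitively.

\begin{lemma}\label{lem:planes}
The action of $\Gamma[2]$ on $M^{(3)}$ factors through $\Sp(\bar H)$. There is an equivariant function $\nu$ on planes such that $f[c]=\nu(\bar U(c))$ for all $3$-curves $c$.
\end{lemma}

\begin{proof}
We have $\Gamma[2]/\Gamma[12]\cong\Gamma[2]/\Gamma[4]\times\Sp(\bar H)$. By Lemma \ref{lem:level}, an irreducible summand of $M^{(3)}$ has the form $\varepsilon\otimes N$, where $\varepsilon$ is a character with values $\pm1$ and $N$ is a nontrivial irreducible $\Sp(\bar H)$-module.

Some $3$-curve $c$ has a nonzero image $x$ in this summand. The stabilizer of $U(c)$ in $\Gamma[4]$ maps onto $S(\bar U(c))$. So by \eqref{eq:stab}, $S(\bar U(c))$ fixes $x\in N$, and $\varepsilon$ is trivial on the stabilizer of $U(c)$.

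Suppose that $\varepsilon|_\Lambda\ne1$ for some arc inside $c$. Characters of order $6$ are excluded by Proposition \ref{prop:three}, so $\Lambda$ fixes $x\in N$. This contradicts \eqref{eq:mod3}. Lemma \ref{lem:generate} now gives $\varepsilon=1$.

Thus for each triple $A$, there is an equivariant function $\nu_A$ with $f[c]=\nu_A(\bar U(c))$ whenever $A(c)=A$. Take any arc and geometric basis, and let $A,A'$ be the triples of $c'_{z_3},c'_{z_4}$. Set $U=\bar U(c'_{z_3})$. By Lemma \ref{lem:translation}, $\bar U(c'_{z_4})=s_2U$. Hence
\begin{equation}\label{eq:Y}
f(Y_0)=\nu_A(U),\qquad f(Y_1)=s_2\nu_{A'}(U).
\end{equation}

Let $\zeta=e^{2\pi i/3}$, and take $\chi$ of order $3$ with $\chi(s_1)=\chi(s_2)=\chi(s_3)=\zeta$. Then \eqref{eq:second} and \eqref{eq:kill} give
\[
(1+\zeta)\bigl(\nu_A(U)-\nu_{A'}(U)\bigr)_\chi=0.
\]
The group $\Sp(U^\perp)$ fixes $\nu_A(U)-\nu_{A'}(U)$ and permutes the nontrivial characters of $\Lambda/\Lambda^3$ transitively. So this vector is fixed by $\Lambda$, and is zero by \eqref{eq:mod3}. As $A,A'$ are arbitrary triples with two common points, $\nu_A$ does not depend on $A$.
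\end{proof}

\begin{lemma}\label{lem:relation}
Let $\bar H=\spn{a,b}\oplus U'\oplus U''$ be an orthogonal decomposition into planes, with $a\cdot b=1$. For $v\in U'$, set $U'_v=\{x+(v\cdot x)a\mid x\in U'\}$. Then
\begin{equation}\label{eq:relation}
3\nu(U'_v)-\sum_{u\in U''}\nu(\spn{a,b+v+u})
\end{equation}
is independent of $v$.
\end{lemma}

\begin{proof}
Write $G_0=[c'_0]-[c_0]$. Since $g=3$, the curve $c'_0$ with its outer disk is a $3$-curve. By equivariance, we may assume that $a$ comes from $\alpha$, that $U'=\bar U(c'_0)^\perp$, and that $U''=\bar U(c_0)$. We identify $\Lambda/\Lambda^3$ with $U'\oplus U''$ by Lemma \ref{lem:translation}. Then $U''$ is generated by $z_1z_2$ and $z_2z_3$.

Take $\chi$ of order $3$, trivial on $U''$, with $\chi(s_2)=\zeta$. Then $\chi(s_3)\ne1$ and $\chi(z_2y_n)=\zeta^n$. So $f(G_1)_\chi=f(G_2)_\chi=0$ by \eqref{eq:kill}. Now \eqref{eq:second} and \eqref{eq:Y} give
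\[
f(G_0)_\chi=(2-(1+\zeta)\zeta)f(Y_0)_\chi=3f(Y_0)_\chi.
\]
The group $\Sp(U')$ fixes $f(G_0)$ and $f(Y_0)$, so this holds for every $\chi\ne1$ which is trivial on $U''$. Hence the sum of the nine $U''$-translates of
\[
f(G_0)-3f(Y_0)=\nu(U')-\nu(U'')-3f(Y_0)
\]
is fixed by $\Lambda$. The sum of the translates of $\nu(U'')$ is itself fixed by $\Lambda$, because translations by $U'$ fix $\nu(U'')$. Therefore $9\nu(U')-3\sum_{u}\nu(\spn{a,b+u})$ is fixed by $\Lambda$. Translating it by $v$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:genus3}]
Composition with $\nu$ embeds the dual of $M^{(3)}$, equivariantly for $\SM_3$, in the space of functions $\psi$ on planes which satisfy Lemma \ref{lem:relation} in place of $\nu$. Constants satisfy this condition too. By Frobenius reciprocity, each irreducible submodule contains a nonzero function invariant under $S(U_0)$, for any chosen plane $U_0$. We determine these functions.

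For a plane $U$, consider the $2\times2$ matrix of intersection numbers between symplectic bases of $U$ and $U_0$. By Witt's theorem, $S(U_0)$ has six orbits on planes:
\begin{enumerate}
\item $U=U_0$;
\item the determinant is $1$ and $\dim(U\cap U_0)=1$;
\item the determinant is $1$ and $U\cap U_0=0$;
\item the determinant is $-1$;
\item the matrix has rank $1$;
\item the matrix is zero.
\end{enumerate}
Let $\psi_1,\dots,\psi_6$ be the values of an invariant function $\psi$.

The decomposition in Lemma \ref{lem:relation} is arbitrary, so we may place $U_0$ in any position relative to it. Let $e,e^*$ be a symplectic basis of $U'$, and let $d,d^*$ be one of $U''$. Expression \eqref{eq:relation} takes the following values.
\[
\begin{array}{c|c|l}
U_0&v&\text{value}\\ \hline
U'&0&3\psi_1-9\psi_6\\
&e&3\psi_2-9\psi_5\\ \hline
\spn{b+e,e^*}&0&3\psi_2-9\psi_5\\
&e&3\psi_5-\psi_2-8\psi_3\\
&-e&3\psi_4-9\psi_4\\ \hline
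\spn{b+d,d^*}&0&3\psi_6-3(\psi_2+\psi_4+\psi_5)\\
&e&3\psi_5-3(\psi_3+\psi_4+\psi_5)
\end{array}
\]
The values within each block are equal. After subtracting a constant so that $\psi_4=0$, we get
\[
(\psi_1,\dots,\psi_6)=\psi_5\cdot(12,3,0,0,1,4).
\]
Since $M^{(3)}$ has no trivial summand, it has at most one irreducible summand. By Lemma \ref{lem:jones}, it has exactly one.

To identify it, let $\mathsf A$ be the adjacency operator of the graph which defines $E_3$. Let $\phi$ be the image under $\mathsf A+10$ of the characteristic function of the four lines in $U_0$. Then $\phi$ lies in the sum of $E_3$ and the constants. Summing $\phi$ over the four lines of a plane $U$ counts the orthogonal pairs of a line of $U$ and a line of $U_0$, plus nine times the number of common lines. On the six orbits this gives
\[
(40,13,4,4,7,16)=4+3\cdot(12,3,0,0,1,4).
\]
So the dual of $M^{(3)}$ lies in an equivariant image of $(E_3\oplus\Q)\otimes\C$. As $E_3$ is irreducible and self-dual, $M^{(3)}\cong E_3\otimes\C$.
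\end{proof}

\begin{thebibliography}{99}
\bibitem{ACampo} N. A'Campo, {\em Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. 54 (1979).
\bibitem{BMS} H. Bass, J. Milnor and J.-P. Serre, {\em Solution of the congruence subgroup problem for $SL_n$ $(n\ge3)$ and $Sp_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES 33 (1967).
\bibitem{BH} J. S. Birman and H. M. Hilden, {\em On the mapping class groups of closed surfaces as covering spaces}, Ann. of Math. Studies 66, 1971.
\bibitem{BCM} T. Brendle, L. Childers and D. Margalit, {\em Cohomology of the hyperelliptic Torelli group}, Israel J. Math. 195 (2013).
\bibitem{BM} T. Brendle and D. Margalit, {\em Point pushing, homology, and the hyperelliptic involution}, Michigan Math. J. 62 (2013).
\bibitem{BMP} T. Brendle, D. Margalit and A. Putman, {\em Generators for the hyperelliptic Torelli group and the kernel of the Burau representation at $t=-1$}, Invent. Math. 200 (2015).
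\bibitem{Colombo} E. Colombo, {\em The mixed Hodge structure on the fundamental group of hyperelliptic curves and higher cycles}, J. Algebraic Geom. 11 (2002).
\bibitem{Endo} H. Endo, {\em Meyer's signature cocycle and hyperelliptic fibrations}, Math. Ann. 316 (2000).
\bibitem{Gaifullin} A. A. Gaifullin, {\em Finite generation, algebraicity, and representation stability for homology of Torelli groups}, arXiv:2606.13517.
\bibitem{GW} R. Goodman and N. R. Wallach, {\em Symmetry, representations, and invariants}, Grad. Texts in Math. 255, Springer, 2009.
\bibitem{Hain} R. Hain, {\em Finiteness and Torelli spaces}, in Problems on mapping class groups and related topics, Proc. Sympos. Pure Math. 74, 2006.
\bibitem{HS} S. Hirose and M. Sato, {\em A minimal generating set of the level $2$ mapping class group of a non-orientable surface}, Math. Proc. Cambridge Philos. Soc. 157 (2014).
\bibitem{Johnson} D. Johnson, {\em The structure of the Torelli group III}, Topology 24 (1985).
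\bibitem{Jones} V. F. R. Jones, {\em Hecke algebra representations of braid groups and link polynomials}, Ann. of Math. 126 (1987).
\bibitem{Kasahara} Y. Kasahara, {\em An expansion of the Jones representation of genus $2$ and the Torelli group}, Algebr. Geom. Topol. 1 (2001).
\bibitem{KM} K. Kordek and D. Margalit, {\em Representation stability in the level $4$ braid group}, Math. Z. 302 (2022).
\bibitem{LW} M. Luo and T. Watanabe, {\em Remarks on Collino cycles and hyperelliptic Johnson homomorphisms}, preprint.
\bibitem{Mennicke} J. Mennicke, {\em Zur Theorie der Siegelschen Modulgruppe}, Math. Ann. 159 (1965).
\bibitem{Mess} G. Mess, {\em The Torelli groups for genus $2$ and $3$ surfaces}, Topology 31 (1992).
\bibitem{Morita} S. Morita, {\em Casson's invariant for homology $3$-spheres and characteristic classes of surface bundles I}, Topology 28 (1989).
\bibitem{Spiridonov} I. Spiridonov, {\em On the second homology of the genus $3$ hyperelliptic Torelli group}, arXiv:2601.12605.
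\bibitem{Tavgen} O. I. Tavgen', {\em Bounded generation of Chevalley groups over rings of algebraic $S$-integers}, Math. USSR-Izv. 36 (1991).
\bibitem{Tshishiku} B. Tshishiku, {\em Borel's stable range for the cohomology of arithmetic groups}, J. Lie Theory 29 (2019).
\bibitem{Wenzl} H. Wenzl, {\em Hecke algebras of type $A_n$ and subfactors}, Invent. Math. 92 (1988).
\end{thebibliography}

\end{document}
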